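\documentclass{amsart}
\usepackage{amsmath,amssymb,mathrsfs,enumitem}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newtheorem{hyp}[thm]{Hypothesis}
\numberwithin{equation}{section}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\fM}{\mathfrak{M}}
\newcommand{\fN}{\mathfrak{N}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\HR}{\mathscr{H}}
\newcommand{\sD}{\mathscr{D}}
\newcommand{\sQ}{\mathscr{Q}}
\newcommand{\sE}{\mathscr{E}}
\newcommand{\sB}{\mathscr{B}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\dom}{\mathcal{D}}
\newcommand{\fdom}{\mathcal{Q}}
\newcommand{\sN}{\mathsf{N}}
\newcommand{\Id}{\mathrm{d}}
\newcommand{\vp}{\varphi}
\newcommand{\ve}{\varepsilon}
\newcommand{\Ent}{\mathrm{Ent}}
\newcommand{\supp}{\mathrm{supp}}
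\newcommand{\SP}[2]{\langle #1|#2\rangle}
\renewcommand{\Re}{\mathrm{Re}}
\renewcommand{\Im}{\mathrm{Im}}

\begin{document}

\title[Planck's law]{Planck's law from Dirichlet-Pauli-Fierz dynamics\\ at arbitrary coupling}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider spinless charged particles that are confined to a bounded region and minimally coupled to the quantized radiation field, which carries an arbitrary continuous, nonzero photon distribution. We prove that this system has a normal stationary state of finite kinetic energy if and only if the distribution obeys Planck's law below the ultraviolet cutoff. For all other distributions the time averaged relative entropy diverges along every trajectory. For black-body radiation every normal state converges to the equilibrium state. These results hold for all nonzero values of the charge. They require no infrared regularization, no golden rule condition, and no information on the spectrum of the particles.
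\end{abstract}
\maketitle

\section{Introduction and main results}

\subsection{General introduction}

The purpose of this article is to deduce Planck's radiation law from the dynamics of nonrelativistic quantum electrodynamics. The law is usually obtained by postulating a Gibbs state for the photons. Behind this postulate stands a dynamical assertion: a speck of matter keeps redistributing energy among the modes of the surrounding radiation, unless that radiation is black. Ehrenfest \cite{Eh} pointed out that Planck's harmonic resonators cannot do this. Einstein \cite{Ei} and Pauli \cite{Pa} later obtained the law from rate equations, the former for absorption and emission, the latter for Compton scattering. We shall prove the assertion for the exact time evolution of the Dirichlet-Pauli-Fierz model, whose operators at zero temperature were studied by Matte \cite{M17,M19}.

The speck consists of $N\ge1$ identical spinless bosons or fermions in a bounded, open, connected set $\Lambda\subset\RR^3$ with arbitrary boundary. Their Hilbert space $\HR_{\rm at}$ is the symmetric or antisymmetric subspace of $L^2(\Lambda^N)$. Their positions are called $q_1,\dots,q_N$, and $S$ denotes $-\frac12$ times the Dirichlet-Laplacian. The radiation fills all of $\RR^3$. The \emph{coefficients} of the model are an electrostatic potential $V$, a form factor $\chi$, which contains the charge, and the mean number $\nu(k)$ of photons per mode with momentum $k$.

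\begin{hyp}\label{hyp}
The following is assumed in the whole article.
\begin{enumerate}[leftmargin=0.8cm]
\item[(1)] $V:\Lambda^N\to\RR$ is permutation symmetric, and multiplication by $V$ is bounded from $H_0^1(\Lambda^N)$ to $L^2(\Lambda^N)$.
\item[(2)] $\chi:(0,\infty)\to\RR$ is bounded. For some $\varkappa\in(0,\infty]$ it vanishes on $[\varkappa,\infty)$, is continuous on $(0,\varkappa)$, and is nonzero on a dense subset of $(0,\varkappa)$.
\item[(3)] $\nu:\RR^3\setminus\{0\}\to[0,\infty)$ is continuous, does not vanish identically on $\{0<|k|<\varkappa\}$, and
$\int(1+\nu(k))\chi(|k|)^2(|k|^{-1}+|k|)\,\Id k<\infty$.
\end{enumerate}
\end{hyp}

This covers Coulomb potentials, sharp and Gaussian cutoffs, and smooth, compactly supported radial charge distributions. The function $\nu$ need not be isotropic.

We describe the radiation in the Araki-Woods representation \cite{AW}, using signed frequencies as in \cite{JP96}. Equip $\cX:=(\RR\setminus\{0\})\times S^2$ with the measure $\lambda^2\Id\lambda\,\Id n$. Let $\mathfrak k$ be the space of square-integrable $F:\cX\to\CC^3$ with $n\cdot F(\lambda,n)=0$, and let $\mathscr F$ be the bosonic Fock space over $\mathfrak k$, with vacuum $\Omega_{\rm f}$. Put
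\[
\theta(\lambda,n):=(1+\nu(\lambda n))^{1/2},\qquad\theta(-\lambda,n):=\nu(\lambda n)^{1/2},\qquad\lambda>0,
\]
and $f^\#(\lambda,n):=\overline{f(-\lambda,n)}$. We denote by $\fh$ the real space of all transversal $f$ with $f=f^\#$ and $\theta f\in\mathfrak k$, normed by $\|\theta f\|$. Its elements are determined by the photon wave functions $\lambda n\mapsto f(\lambda,n)$, $\lambda>0$. For $f\in\fh$ we set
\[
\vp(f):=2^{-1/2}\big(a^\dagger(\theta f)+a(\theta f)\big),\qquad W(f):=e^{i\vp(f)}.
\]
The operators $W(f)$ generate a von Neumann algebra $\fM_{\rm f}$, on which $\Omega_{\rm f}$ defines the quasi-free state with photon distribution $\nu$. The algebra of observables is
\[
\fM:=\mathcal B(\HR_{\rm at})\,\bar\otimes\,\fM_{\rm f}\otimes1\quad\text{acting on}\quad\HR:=\HR_{\rm at}\otimes\mathscr F\otimes\ell^2 .
\]
The last factor only serves to make every normal state a vector state. Normal states describe particles in an arbitrary state, together with radiation that is distributed according to $\nu$ far away from them.

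The vector potential $A_\mu(x):=\vp(G_{\mu,x})$ and the velocities are given by
\[
G_{\mu,x}(\lambda,n):=\frac{\chi(|\lambda|)}{|\lambda|^{1/2}}e^{-i\lambda n\cdot x}(e_\mu-n_\mu n),\qquad v_j:=-i\nabla_{q_j}-A(q_j).
\]
We write $\dom(\cdot)$ for domains and $\fdom(\cdot)$ for form domains, and abbreviate
\[
L_{\rm f}:=\Id\Gamma(\lambda),\qquad\sN:=1+\Id\Gamma(1+|\lambda|),\qquad\sD:=\dom(S)\cap\dom(\sN).
\]
The kinetic energy $T$ is the Friedrichs extension of $\frac12\sum_jv_j^2$ defined on $\sD$. By Prop.~\ref{propdyn} below, $K:=T+V+L_{\rm f}$ is essentially selfadjoint on $\sD$, and
\[
\tau^t(X):=e^{itK}Xe^{-itK},\qquad X\in\fM,\ t\in\RR,
\]
defines a group of automorphisms of $\fM$. A state $\omega$ is \emph{stationary} if $\omega\circ\tau^t=\omega$ for all $t$. A normal state has \emph{finite kinetic energy} if $\omega(T):=\sup_m\omega(T\wedge m)<\infty$.

\subsection{The main theorem}

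\begin{thm}\label{thmmain}
The following statements are equivalent.
\begin{enumerate}[leftmargin=0.8cm]
\item[{\rm(a)}] There is a normal stationary state of finite kinetic energy.
\item[{\rm(b)}] There is some $\beta\in(0,\infty)$ such that
\begin{equation}\label{planck}
\nu(k)=\frac{1}{e^{\beta|k|}-1},\qquad0<|k|<\varkappa.
\end{equation}
\end{enumerate}
\end{thm}

\begin{proof}
We show (a)$\Rightarrow$(b) in Sect.~\ref{secplanck} and (b)$\Rightarrow$(a) in Sect.~\ref{secexist}.
\end{proof}

Modes with $|k|\ge\varkappa$ are not coupled to the particles, so nothing can be said about them. The next two results describe the time evolution on the two sides of this alternative. For $\gamma>0$, let $\omega_0$ be the product of the state on $\mathcal B(\HR_{\rm at})$ with density matrix $e^{-\gamma S}/\mathrm{Tr}\,e^{-\gamma S}$ and the quasi-free state on $\fM_{\rm f}$. We write $\Ent(\cdot|\cdot)\in[0,\infty]$ for Araki's relative entropy.

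\begin{cor}\label{corent}
Suppose that \eqref{planck} fails for every $\beta$. Then, for every $\gamma>0$ and every normal state $\eta$,
\[
\lim_{t\to\infty}\frac1t\int_0^t\Ent(\eta\circ\tau^s|\omega_0)\,\Id s=\infty.
\]
\end{cor}

\begin{proof}
See Sect.~\ref{secexist}.
\end{proof}

\begin{thm}\label{thmrte}
Let $\beta\in(0,\infty)$ and $\nu(k)=(e^{\beta|k|}-1)^{-1}$ for all $k\ne0$. Then $\tau$ has a faithful normal $\beta$-KMS state $\omega$ of finite kinetic energy. Its Liouvillean has a simple eigenvalue at zero and is otherwise purely absolutely continuous. For every normal state $\eta$,
\[
\lim_{|t|\to\infty}\eta(\tau^t(X))=\omega(X),\qquad X\in\fM.
\]
\end{thm}

\begin{proof}
See Prop.~\ref{propkms} and Sect.~\ref{secrte}.
\end{proof}

\begin{rem}
The energy condition in (a) holds automatically if $\Ent(\omega|\omega_0)<\infty$; see Lem.~\ref{lemcomp}. We do not know whether it can be dropped altogether. Spin, polarized radiation, and unbounded $\Lambda$ are not covered, and we obtain no rates in Cor.~\ref{corent} or Thm.~\ref{thmrte}.
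\end{rem}

\subsection{Brief remarks on earlier results}

The closest predecessor of Thm.~\ref{thmmain} is due to Derezi\'nski and Jak\v si\'c \cite{DJ}; see also the survey \cite[\S18]{DJP26}, and \cite{MMS} for several thermal reservoirs. They consider finitely many levels with a weak linear coupling to the field. Under golden rule conditions, they show that there is no normal stationary state if $\nu$ is non-thermal at the Bohr frequencies. Such second order arguments see $\nu$ only at finitely many frequencies and therefore cannot single out \eqref{planck}. Haag, Kastler, and Trych-Pohlmeyer \cite{HKT} derive the KMS condition from stability under \emph{all} small local perturbations. In Thm.~\ref{thmmain} there is one fixed interaction, namely the physical one.

Return to equilibrium for finitely many levels at weak linear coupling is proved in \cite{JP96,BFS,DJ,FM}. Strong coupling with small tunneling is treated in \cite{KMS}, and weakly anharmonic oscillators in \cite{Ko}. M{\o}ller \cite{Mo} obtains structural results on Liouvilleans at arbitrary linear coupling. For classical systems there is a non-perturbative theory \cite{JP98}. We know of no published version of Thm.~\ref{thmmain} or Thm.~\ref{thmrte} for minimal coupling, even at small charge.

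Several ideas used below are borrowed. Asymptotic fields go back to \cite{HK}, and their use at positive temperature to \cite{Ro}. The analytic continuation of the Compton amplitude is a form of the dispersion relations of \cite{GGT}. The inversion of the light ray transform in Lem.~\ref{lemray} follows the idea of \cite{St}. That scattering restricts additive conserved quantities is the theme of \cite{CM}, and Sect.~\ref{secplanck} may be read as an exact version of Pauli's argument \cite{Pa}.

\subsection{Organization, proof strategies, and further results}

\begin{enumerate}[leftmargin=*]
\item[$\triangleright$] In Sect.~\ref{secbasic} we construct the dynamics. Sect.~\ref{secwaves} contains three lemmas on plane waves.
\item[$\triangleright$] In Sect.~\ref{secasymp} we show that the modular group of a stationary state acts on the incoming and on the outgoing photons in the same way, with one-photon generator $h=\log(1+1/\nu)$. Thus $h$ is conserved in scattering.
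\item[$\triangleright$] The commutator of incoming and outgoing fields is an operator-valued Compton amplitude. In Sect.~\ref{seccompton} we use causality to continue it from any band of frequencies to infinite frequency, where only the diamagnetic term survives. This recovers the particle density at the frequency transferred in the scattering.
\item[$\triangleright$] In Sect.~\ref{secgap} we prove that the density fluctuates at \emph{every} frequency. This replaces all golden rule conditions. The proof uses waves that imitate, up to a given time, a beam of very high frequency.
\item[$\triangleright$] It follows that the change of $h$ in scattering depends on the energy transfer only. This functional equation is solved in Sect.~\ref{secplanck}.
\item[$\triangleright$] In Sect.~\ref{secexist} we construct the equilibrium state. In Sect.~\ref{secrte} we show that only scalars commute with all asymptotic fields, and deduce Thm.~\ref{thmrte}.
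\end{enumerate}

\section{Basic definitions and the dynamics}\label{secbasic}

\subsection{The free field}

We use the following facts from \cite{AW} and \cite[Ch.~17]{DG}. The algebra $\fM_{\rm f}$ is a factor. Its commutant is generated by the Weyl operators $W'(g)$ obtained upon replacing $\theta$ by $\theta'(\lambda,n):=\theta(-\lambda,n)$. On the open set $\cX_+:=\{(\lambda,n)|\,\nu(|\lambda|n)>0\}$ we define
\[
h(\lambda,n):=\mathrm{sgn}(\lambda)\log\big(1+1/\nu(|\lambda|n)\big).
\]
Let $\fh_+$ consist of all $f\in\fh$ vanishing outside $\cX_+$. The state given by $\Omega_{\rm f}$ is faithful on the algebra generated by $W(\fh_+)$, with modular group $W(f)\mapsto W(e^{-ish}f)$. Moreover, $\fM$ is the tensor product of this algebra and a type~I factor.

We put $f_t:=e^{-it\lambda}f$, so that $W(f_t)=e^{-itL_{\rm f}}W(f)e^{itL_{\rm f}}$.

\begin{lem}\label{lemfree}
Let $f\in\fh_+$, $X\in\fM$, and $\psi\in\HR$.
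\begin{enumerate}[leftmargin=0.8cm]
\item[{\rm(1)}] $\sup_t\|(W(f_t)-W(g_t))\psi\|\to0$ as $g\to f$ in $\fh$.
\item[{\rm(2)}] $W(f_t)\to e^{-\|\theta f\|^2/4}$ weakly as $|t|\to\infty$.
\item[{\rm(3)}] $[X,W(f_t)]\to0$ strongly as $|t|\to\infty$.
\end{enumerate}
\end{lem}

\begin{proof}
Part (1) is checked on finite particle vectors. Part (2) is checked on exponential vectors, using the Riemann-Lebesgue lemma. The same lemma gives norm convergence in (3) if $X$ belongs to the span $\mathfrak A$ of the operators $C\otimes W(g)$.

For general $X$, it suffices to prove (3) on vectors $\psi=\psi_1\otimes W(g)\Omega_{\rm f}$ with normalized $\psi_1\in\HR_{\rm at}\otimes\ell^2$, because these form a cyclic set for $\fM'$. Let $\ve>0$. The closure of $\fM_{\rm f}'\Omega_{\rm f}$ is the Fock space over $\{\theta'\ne0\}\supset\cX_+$. Hence there is some $B'\in\fM_{\rm f}'$ with $\|(W(f)-B')\Omega_{\rm f}\|<\ve$. Put $B'_t:=e^{-itL_{\rm f}}B'e^{itL_{\rm f}}\in\fM_{\rm f}'$. By the Weyl relations, $\|W(f_t)\psi-c_tB_t'\psi\|<\ve$ with phases $c_t$. By Kaplansky's theorem we find $X_0\in\mathfrak A$ with $\|X_0\|\le\|X\|$ and $(1+\|B'\|)\|(X-X_0)\psi\|<\ve$. Then $\|[X-X_0,W(f_t)]\psi\|\le(2\|X\|+1)\ve$ for all $t$.
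\end{proof}

\subsection{Construction of the dynamics}

Put $\sQ:=\fdom(S)\cap\fdom(\sN)$.

\begin{prop}\label{propdyn}
The operator $K$ is essentially selfadjoint on $\sD$, and $e^{itK}$ restricts to a strongly continuous group on $\sQ$. Furthermore, $T$ is affiliated with $\fM$, and $\tau^t(\fM)=\fM$.
\end{prop}

\begin{proof}
The diamagnetic inequality $|\nabla\|\psi(q)\||^2\le\sum_j\|v_j\psi(q)\|^2$, see \cite[Thm.~2.1]{M19}, implies $\|V\psi\|\le C\|(T+1)^{1/2}\psi\|$. The main theorem of \cite{M17} concerns Dirichlet-Pauli-Fierz operators with a dispersion relation $\varpi$ and a divergence free coupling function that is bounded with values in $\fdom(\varpi^{-1}+\varpi)$. It says that they are selfadjoint on the intersection of the domains of $S+V$ and $\Id\Gamma(\varpi)$. We apply it on $\Lambda^N$ with $\varpi=1+|\lambda|$. Thus, for large $c$, the operator $M:=T+V+\sN+c\ge\frac12T+\sN$ is selfadjoint on $\sD$. Its form domain is $\sQ$, and $K$ is $M$-bounded.

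For $\psi$ in the core $\dom(S)\otimes\dom(\sN^2)$ of $M$,
\[
\Im\SP{K\psi}{M\psi}=\Im\SP{T\psi}{(\sN-L_{\rm f})\psi}=\frac12\sum_j\Im\SP{v_j\psi}{[v_j,\sN-L_{\rm f}]\psi}.
\]
By Hyp.~\ref{hyp}(3), the last commutator is a field operator bounded relative to $\sN^{1/2}$. Hence $|\Im\SP{K\psi}{M\psi}|\le C\SP{\psi}{M\psi}$. The first two assertions now follow from Nelson's commutator theorem \cite{FL,Fr}.

The unitaries on $\ell^2$ and the operators $W'(g)$, with $g$ bounded and compactly supported in $\cX$, generate $\fM'$. They preserve $\sD$ and commute with $T$ there. So $T$ and $T+V$ are affiliated with $\fM$. Since $e^{itL_{\rm f}}$ normalizes $\fM$, Trotter's formula yields $\tau^t(\fM)=\fM$.
\end{proof}

\subsection{Classical waves and Heisenberg equations}

Let
\[
\cO:=\{(\lambda,n)\in\cX_+|\,\chi(|\lambda|)\ne0\},\qquad\check f(\lambda,n):=\tfrac i2\,\mathrm{sgn}(\lambda)|\lambda|^{3/2}\chi(|\lambda|)f(\lambda,n).
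\]
The set $\cO$ is open and nonempty. Let $\fh_0$ consist of all bounded $f\in\fh$ with compact support in $\cX_+$ and $\check f\in C_0^\infty(\cO)$. It is dense in $\fh_+$. For $f$ in the complex span of $\fh_0$ we define the divergence free wave
\[
a_f(x,t):=\int_{S^2}\int_\RR\check f(\lambda,n)e^{-i\lambda(t-n\cdot x)}\,\Id\lambda\,\Id n.
\]
It decays rapidly in $t$, uniformly in $x\in\Lambda$, and $\overline{a_f}=a_{f^\#}$. For $f\in\fh_0$, the operator $W(f_t)$ preserves $\sQ$ and $\fdom(T)$, and the canonical commutation relations give
\begin{equation}\label{shift}
W(f_t)^*v_jW(f_t)=v_j-a_f(q_j,t).
\end{equation}

For bounded functions $u$ and vector fields $a$ on $\Lambda$, the density and the current are
\[
\rho(u):=\sum_{j=1}^Nu(q_j),\qquad J(a):=\sum_{j=1}^Na(q_j)\cdot v_j.
\]
The current is defined on $\fdom(T)$, and it is symmetric if $a$ is smooth, real, and divergence free. For possibly time dependent $u$ and $a$ we put $\rho_t(u):=\tau^t(\rho(u(\cdot,t)))$ and $J_t(a):=e^{itK}J(a(\cdot,t))e^{-itK}$. Finally,
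\[
\Phi_f(t):=\tau^t(W(f_t)),\qquad Z_f(t):=-J_t(a_f)+\tfrac12\rho_t(a_f\cdot a_f).
\]
We call $\psi\in\HR$ \emph{regular} if $t\mapsto e^{-itK}\psi$ is locally bounded in $\fdom(T)$. This map is then weakly continuous in $\fdom(T)$. All vectors in $\sQ$ are regular.

\begin{lem}\label{lemheis}
Let $f\in\fh_0$ and $u\in C^\infty(\RR^3,\RR)$, and let $\psi$ be regular. Then
\begin{equation}\label{duhamel}
\Phi_f(t)\psi-\Phi_f(s)\psi=i\int_s^t\Phi_f(r)Z_f(r)\psi\,\Id r.
\end{equation}
Moreover, $t\mapsto\rho_t(u)\psi$ has the weak derivative $D_u\psi$ at $t=0$, where $D_u:=J(\nabla u)-\frac i2\rho(\Delta u)$. If $\psi\in\sQ$, then $\Phi_f(t)^*\psi\in\sQ$ has the derivative $-iZ_f(t)\Phi_f(t)^*\psi$.
\end{lem}

\begin{proof}
Let $\psi,\psi'\in\sQ$. The orbits $\psi_t:=e^{-itK}\psi$ and $\psi'_t:=e^{-itK}\psi'$ are continuous in $\sQ$ and continuously differentiable in the dual of $\sQ$. In the derivative of $\SP{\psi'_t}{W(f_t)\psi_t}$ the contributions of $L_{\rm f}$ cancel. With the commutator read as a form, \eqref{shift} therefore gives
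\[
\frac{\Id}{\Id t}\SP{\psi'}{\Phi_f(t)\psi}=i\SP{\psi'_t}{[T,W(f_t)]\psi_t}=i\SP{Z_f(t)\Phi_f(t)^*\psi'}{\psi}.
\]
The vector $Z_f(t)\Phi_f(t)^*\psi'$ is continuous in $t$, so this proves the last assertion. It follows that the outer equality holds for all $\psi\in\HR$. For regular $\psi$ we may move the symmetric operator $Z_f(t)$ to the right, which yields \eqref{duhamel}. The same argument applies to $\rho_t(u)$, because $i[T,\rho(u)]=D_u$.
\end{proof}

\section{Three lemmas on plane waves}\label{secwaves}

We write Schwartz functions on $\RR$ as $\alpha(s)=\int\hat\alpha(\lambda)e^{-i\lambda s}\Id\lambda$. Let $I\neq\emptyset$ be an open interval. A tempered distribution is said to have the \emph{gap} $I$ if it vanishes on all $\alpha$ with $\hat\alpha\in C_0^\infty(I)$. We shall repeatedly use the following fact:
\begin{equation}\label{halfline}
\text{A tempered distribution with a gap and with support in a half-line is zero.}
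\end{equation}
Indeed, its Fourier transform is the boundary value of a function holomorphic in a half-plane, and it vanishes on an interval.

Fix $d$ with $\Lambda\subset\{|x|\le d\}$. For $t_1\le\infty$, let $\sB_{t_1}$ be the Banach space of continuous $\CC^3$-valued fields on $\overline\Lambda\times(-\infty,t_1)$ with finite norm
\[
\|a\|_{t_1}:=\sup_{t<t_1}|a(t)|_\Lambda+\int_{-\infty}^{t_1}|a(t)|_\Lambda\,\Id t,\qquad|a(t)|_\Lambda:=\sup_{x\in\Lambda}|a(x,t)|.
\]
A \emph{plane wave} with profile $\alpha$ is a field $e\,\alpha(t-n\cdot x)$, where $n\in S^2$, $e\in\CC^3$, $e\cdot n=0$, and $\alpha$ is a Schwartz function. Its norm is at most $C|e|\,\|\alpha\|_{W^{1,1}(-\infty,t_1+d)}$.

\begin{lem}\label{lemdense}
Let $I\times\Sigma\subset\cO$, with an open interval $I$ and a nonempty open set $\Sigma\subset S^2$.
\begin{enumerate}[leftmargin=0.8cm]
\item[{\rm(1)}] Let $\mu$ be a bounded functional on $\sB_{t_1}$ vanishing on all $a_f$ with $\check f\in C_0^\infty(I\times\Sigma)$. Then $\mu$ vanishes on the plane waves of all directions with $\hat\alpha\in C_0^\infty(I)$.
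\item[{\rm(2)}] If $t_1<\infty$, then every real field that is a finite sum of plane waves is a limit in $\sB_{t_1}$ of waves $a_f$ with $f\in\fh_0$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $e\in\CC^3$ and $\hat\alpha\in C_0^\infty(I)$. The map $n\mapsto(n\times e)\,\alpha(t-n\cdot x)\in\sB_{t_1}$ is real analytic by Bernstein's inequality. Its averages against functions in $C_0^\infty(\Sigma)$ are annihilated by $\mu$. Hence $\mu$ annihilates it for $n\in\Sigma$, and then for all $n\in S^2$. This proves (1).

If $t_1<\infty$, then $\alpha\mapsto\mu((n\times e)\,\alpha(t-n\cdot x))$ is a tempered distribution supported in $(-\infty,t_1+d]$ with the gap $I$. It vanishes by \eqref{halfline}. Part (2) follows from the Hahn-Banach theorem upon taking real parts.
\end{proof}

\begin{lem}\label{lemray}
Let $(\mu_t)_{t\in\RR}$ be a bounded, measurable family of complex measures on $\overline\Lambda$, and let $I$ be a bounded open interval. Suppose that
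\begin{equation}\label{ray}
\int_\RR\int_{\overline\Lambda}e^{i\kappa\cdot x}\alpha(t-n\cdot x)\,\Id\mu_t(x)\,\Id t=0
\end{equation}
for all $n\in S^2$, $\kappa\perp n$, and $\hat\alpha\in C_0^\infty(I)$. Then $t\mapsto\mu_t(u)$ has the gap $I$ for every $u\in C(\overline\Lambda)$.
\end{lem}

\begin{proof}
Let $\hat\zeta\in C_0^\infty(I)$, and let $\vartheta\in C_0^\infty(\RR^3)$ be supported in $\{|k|>\sup_{\lambda\in I}|\lambda|\}$. Writing $k=\kappa+\lambda n$ with $\kappa\perp n$, we see that
\[
u_n(x,t):=\int_{\RR^3}|k|\vartheta(k)\hat\zeta(n\cdot k)e^{ik\cdot x-i(n\cdot k)t}\,\Id k
\]
is a superposition of the test functions in \eqref{ray}. Since $\int_{S^2}F(n\cdot k)\,\Id n=\frac{2\pi}{|k|}\int_{-|k|}^{|k|}F(\lambda)\,\Id\lambda$, we have $\int u_n(x,t)\,\Id n=2\pi\zeta(t)\int\vartheta(k)e^{ik\cdot x}\Id k$. Consequently, the Fourier transform of the compactly supported measure $\int\zeta(t)\mu_t\,\Id t$ vanishes for large $|k|$. Being entire, it vanishes identically.
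\end{proof}

Let $\widehat\HR$ and $\widehat\sQ$ be defined like $\HR$ and $\sQ$, with $L^2(\Lambda^N)$ in place of $\HR_{\rm at}$. Let $\Pi$ be the orthogonal projection of $\widehat\HR$ onto $\HR$. The next lemma expresses that a slow particle cannot absorb a hard photon, because the recoil energy is too large.

\begin{lem}\label{lemosc}
Let $I\subset\RR$ be any interval and $w\in L^1(I,\widehat\HR)$. Let $f_m\in\fh_0$ be such that the waves $a_{f_m}$ are uniformly bounded on $\Lambda\times I$. If $\lambda_m\in\RR$ and $|\lambda_m|\to\infty$, then, for all $n\in S^2$ and all $j$,
\[
\sup_{s,t\in I}\Big\|\int_s^t\Phi_{f_m}(r)e^{irK}\,\Pi\,e^{i\lambda_m(n\cdot q_j-r)}w(r)\,\Id r\Big\|\xrightarrow{\;m\to\infty\;}0.
\]
\end{lem}

\begin{proof}
The supremum is at most $\|w\|_{L^1}$. We may thus assume that $w(r)=\vartheta(r)w_0$, with $\vartheta\in C_0^\infty(\RR)$ and $w_0\in C_0^\infty(\Lambda^N)\otimes\dom(\sN)$. Put $\xi_m:=\Pi e^{i\lambda_mn\cdot q_j}w_0\in\sD$. Then $K\xi_m=\frac12\lambda_m^2\xi_m+O(|\lambda_m|)$ and $\|T^{1/2}\xi_m\|=O(|\lambda_m|)$. By \eqref{duhamel}, uniformly in $r\in I$,
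\[
\frac{\Id}{\Id r}\Big(\vartheta(r)e^{-i\lambda_mr}\Phi_{f_m}(r)e^{irK}\xi_m\Big)=\frac i2\lambda_m^2\,\vartheta(r)e^{-i\lambda_mr}\Phi_{f_m}(r)e^{irK}\xi_m+O(|\lambda_m|).
\]
The error is supported in $\supp(\vartheta)$. After integrating and dividing by $\lambda_m^2$ we find that the supremum is $O(1/|\lambda_m|)$.
\end{proof}

For $\kappa\perp n$ and $m>|\kappa|$ we shall use the tilted directions
\begin{equation}\label{tilt}
n_m:=(1-|\kappa|^2/m^2)^{1/2}n+\kappa/m\in S^2,\qquad m(n_m-n)=\kappa+O(1/m).
\end{equation}

\section{Asymptotic fields in a stationary state}\label{secasymp}

\emph{In Sects.~\ref{secasymp} through~\ref{secplanck}, $\omega=\SP{\Omega}{\cdot\,\Omega}$ is a normal stationary state of finite kinetic energy.} We put $\sE:=\fM'\Omega$ and let $P\in\fM$ be the projection onto $\overline\sE$. It is the support of $\omega$, so $\tau^t(P)=P$. The state $\omega$ is faithful on $\fN:=P\fM P$. Its modular group $\sigma$ on $\fN$ commutes with $\tau$.

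Stationarity means that $\|\tau^t(X)\Omega\|=\|X\Omega\|$ for $X\in\fM$. It also implies
\begin{equation}\label{unif}
\|T^{1/2}e^{-itK}B'\Omega\|\le\|B'\|\,\omega(T)^{1/2},\qquad B'\in\fM',\ t\in\RR.
\end{equation}
Hence all $\psi\in\sE$ are regular, and $\|J_t(a)\psi\|\le C_\psi|a(t)|_\Lambda$.

\begin{prop}\label{propasymp}
For $f\in\fh_+$, the strong limits $W^\pm(f):=\lim_{t\to\pm\infty}\Phi_f(t)P$ exist. They are unitary elements of $\fN$, obey the Weyl relations, and are strongly continuous in $f$. Furthermore, $\omega(W^\pm(f))=e^{-\|\theta f\|^2/4}$ and
\begin{equation}\label{cov}
\tau^t(W^\pm(f))=W^\pm(e^{it\lambda}f),\qquad\sigma_s(W^\pm(f))=W^\pm(e^{-ish}f).
\end{equation}
\end{prop}

\begin{proof}
For $f\in\fh_0$ and $\psi\in\sE$, the limits of $\Phi_f(t)\psi$ exist by \eqref{duhamel} and \eqref{unif}, and
\begin{equation}\label{cook}
\|(W^\pm(f)-\Phi_f(t))\psi\|\le C_\psi\Big|\int_t^{\pm\infty}\big(|a_f(r)|_\Lambda+|a_f(r)|_\Lambda^2\big)\Id r\Big|.
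\end{equation}
We have $\|(\Phi_f(t)-\Phi_g(t))\Omega\|=\|(W(f_t)-W(g_t))\Omega\|$. Lem.~\ref{lemfree}(1) therefore extends the convergence to all $f\in\fh_+$ and gives continuity in $f$. By Lem.~\ref{lemfree}(3),
\[
\|(1-P)\Phi_f(t)\Omega\|=\|[P,W(f_t)]\Omega\|\longrightarrow0,
\]
so $W^\pm(f)\in\fN$. The Weyl relations, and with them unitarity, now pass to the limit. The expectation follows from Lem.~\ref{lemfree}(2), and the first relation in \eqref{cov} from the definition.

By the tensor product decomposition recalled in Sect.~\ref{secbasic}, $\fM$ has a faithful normal state $\omega_1$ whose modular group maps $W(f)$ to $W(f^s)$, where $f^s:=e^{-ish}f$ and $f\in\fh_+$. The functional $\omega+\omega_1((1-P)\cdot(1-P))$ is faithful. Its modular group fixes $P$ and restricts to $\sigma$ on $\fN$. By Connes' cocycle theorem \cite[\S VIII.3]{Ta}, it differs from the modular group of $\omega_1$ by conjugation with unitaries $u_s\in\fM$. Thus
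\[
\sigma_s(P\Phi_f(t)P)=\tau^t\big(Pu_sW(f_t^s)u_s^*P\big).
\]
Applied to $\Omega$, the right hand side differs from $P\Phi_{f^s}(t)\Omega$ by at most $\|[u_s,W(f^s_t)]u_s^*\Omega\|$. This tends to zero by Lem.~\ref{lemfree}(3). As $\Omega$ is separating for $\fN$, the second relation in \eqref{cov} follows.
\end{proof}

Let $\vp^\pm(f)$ be the selfadjoint generator of $r\mapsto W^\pm(rf)$ in $P\HR$. It has a Gaussian distribution in $\omega$, with $\|\vp^\pm(f)\Omega\|^2=\frac12\|\theta f\|^2$. In particular, $\sE\subset\dom(\vp^\pm(f))$. On $\sE$ the operator $\vp^\pm(f)$ is real linear and continuous in $f$, and we extend it complex linearly in $f$.

A functional $\ell$ on $\fM$ is called \emph{admissible} if it is a finite sum of functionals $\SP{\psi'}{\cdot\,\psi}$ with $\psi,\psi'\in\sE$. Given such a representation, $\ell$ can also be applied to sesquilinear forms on $\sE$.

\section{From the Compton amplitude to the density}\label{seccompton}

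For $a,b\in\sB_\infty$ we define a form on $\sE$ by
\begin{equation}\label{defR}
R(a,b):=\int_\RR\rho_t(a\cdot b)\,\Id t+i\iint_{s<t}[J_s(a),J_t(b)]\,\Id s\,\Id t.
\end{equation}
Here the commutator stands for $\SP{J_s(\bar a)\psi'}{J_t(b)\psi}-\SP{J_t(\bar b)\psi'}{J_s(a)\psi}$. By \eqref{unif}, $\ell(R(\cdot,\cdot))$ is a bounded bilinear form on $\sB_\infty$ for every admissible $\ell$.

\begin{lem}\label{lemR}
For $f,g$ in the complex span of $\fh_0$, we have, as forms on $\sE$,
\[
[\vp^-(f),\vp^+(g)-\vp^-(g)]=iR(a_f,a_g).
\]
\end{lem}

\begin{proof}
We may assume that $f,g\in\fh_0$. Let $\vp_t(f)$ generate $r\mapsto\Phi_{rf}(t)$, and let $\psi\in\sE$. In \eqref{duhamel} we replace $f$ by $rf$, let $s\to-\infty$, and differentiate at $r=0$. This shows that $\psi\in\dom(\vp_t(f))$ and
\[
\vp^-(f)\psi=\vp_t(f)\psi+\int_{-\infty}^tJ_s(a_f)\psi\,\Id s.
\]
In the same way, $(\vp^+(g)-\vp^-(g))\psi=-\int_\RR J_t(a_g)\psi\,\Id t$. By \eqref{shift},
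\[
J_t(a_g)\Phi_{rf}(t)\psi=\Phi_{rf}(t)\big(J_t(a_g)-r\rho_t(a_f\cdot a_g)\big)\psi.
\]
Testing with a vector in $\sE$ and differentiating at $r=0$, we obtain $[\vp_t(f),J_t(a_g)]=-i\rho_t(a_f\cdot a_g)$ as forms on $\sE$. The three formulas together give the assertion.
\end{proof}

\begin{prop}\label{propxray}
For $i=1,2$, let $I_i\times\Sigma_i\subset\cO$ be as in Lem.~\ref{lemdense}, with $I_i$ bounded. Let $\ell$ be admissible, and suppose that $\ell(R(a_f,a_g))=0$ whenever $\check f\in C_0^\infty(I_1\times\Sigma_1)$ and $\check g\in C_0^\infty(I_2\times\Sigma_2)$. Then $t\mapsto\ell(\rho_t(u))$ has the gap $I:=I_1+I_2$ for every $u\in C(\overline\Lambda)$.
\end{prop}

\begin{proof}
\emph{Step 1: Analytic continuation.} Let $a$ and $b$ be plane waves with arbitrary fixed directions and polarizations, and with profiles $\alpha$ and $\alpha'$. By the kernel theorem, $\ell(R(a,b))=r(\alpha\otimes\alpha')$ for a tempered distribution $r$ on $\RR^2$. By Lem.~\ref{lemdense}(1), applied to each argument, $r$ vanishes on test functions whose Fourier transforms are supported in $I_1\times I_2$. By \eqref{defR}, $R(a,b)=0$ if $b$ has left $\Lambda$ before $a$ arrives. Hence $r$ is supported in $\{(s,s')|\,s-s'\le2d\}$.

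The test function $\alpha(s-s')\zeta(s')$ has the Fourier transform $\hat\alpha(\lambda)\hat\zeta(\lambda+\lambda')$. Let $\hat\zeta$ be supported in a sufficiently small neighborhood of a point of $I$. Then there is an open interval $I_1'\subset I_1$ with $\supp(\hat\zeta)-I_1'\subset I_2$. So the distribution $\alpha\mapsto r(\alpha(s-s')\zeta(s'))$ has the gap $I_1'$ and is supported in $(-\infty,2d]$. It vanishes by \eqref{halfline}. Thus the Fourier transform of $r$ vanishes on the whole strip $\{\lambda+\lambda'\in I\}$. We conclude that $\ell(R(a,b))=0$ for all plane waves with $\hat\alpha,\hat\alpha'\in C_0^\infty(\RR)$ and $\supp(\hat\alpha)+\supp(\hat\alpha')\subset I$.

\emph{Step 2: The limit of high frequencies.} Fix such $\alpha$ and $\alpha'$. Fix also $n\in S^2$, $\kappa\perp n$, and a real unit vector $e\perp n,\kappa$. With $n_m$ as in \eqref{tilt}, put
\[
a_m:=e\,\alpha(t-n\cdot x)e^{-im(t-n\cdot x)},\qquad b_m:=e\,\alpha'(t-n_m\cdot x)e^{im(t-n_m\cdot x)}.
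\]
The two frequency supports are shifted in opposite directions, so $\ell(R(a_m,b_m))=0$ by Step~1. Let $\psi\in\sE$. We apply Lem.~\ref{lemosc} with $f_m=0$ and $w(s)=\alpha(s-n\cdot q_j)\,e\cdot v_je^{-isK}\psi$, which is integrable by \eqref{unif}. It shows that $\int_{-\infty}^tJ_s(a_m)\psi\,\Id s\to0$ uniformly in $t$. The same holds for $\bar a_m$. Moreover, $\int(\|J_t(b_m)\psi\|+\|J_t(\bar b_m)\psi\|)\,\Id t$ is bounded in $m$. Hence the double integral in \eqref{defR} tends to zero, and we are left with
\[
\int_\RR\ell\big(\rho_t\big(e^{-i\kappa\cdot x}(\alpha\alpha')(t-n\cdot x)\big)\big)\,\Id t=0.
\]
Given $\hat\alpha\in C_0^\infty(I)$, we choose $\alpha'(s)=\alpha_0(\delta s)$ with $\hat\alpha_0\in C_0^\infty(\RR)$ and $\alpha_0(0)=1$, and let $\delta\downarrow0$. This gives \eqref{ray} for $\mu_t(u):=\ell(\rho_t(u))$, and Lem.~\ref{lemray} concludes the proof.
\end{proof}

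\section{Absence of gaps in the spectrum of the density}\label{secgap}

The waves supplied by Lem.~\ref{lemdense}(2) can be enormous after the time $t_1$. This does no harm in the next proof, because the density is a bounded operator and responds only to the past.

\begin{prop}\label{propgap}
Let $\ell$ be admissible and $I\ne\emptyset$ an open interval. Suppose that
\[
t\longmapsto\ell\big(W^-(f)^*\rho_t(u)W^-(f)\big)
\]
has the gap $I$ for all $f\in\fh_0$ and $u\in C(\overline\Lambda)$. Then $\ell(\rho(u))=0$ for all $u\in C(\overline\Lambda)$.
\end{prop}

\begin{proof}
\emph{Step 1: Waves imitating a beam.} Fix $n$, $\kappa$, $e$ as in the previous proof, as well as $c\in\CC$ and a real $\alpha\in C_0^\infty(\RR)$. Put $B(x,t):=(1+ce^{i\kappa\cdot x})\alpha(t-n\cdot x)$, and pick $t_0<\min\supp(\alpha)-d$. The fields
\[
2e\,\Re\big(\alpha(t-n\cdot x)e^{-im(t-n\cdot x)}+c\,\alpha(t-n_m\cdot x)e^{-im(t-n_m\cdot x)}\big)
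\]
are finite sums of plane waves. By \eqref{tilt} they differ from $b_m:=2e\,\Re(Be^{im(n\cdot x-t)})$ by $O(1/m)$ in $\sB_\infty$. Lem.~\ref{lemdense}(2), with $t_1=m$, thus provides $f_m\in\fh_0$ such that
\begin{equation}\label{imit}
\|a_{f_m}-b_m\|_m\xrightarrow{\;m\to\infty\;}0.
\end{equation}
Notice that $b_m$ vanishes on $\Lambda\times(-\infty,t_0]$ and that $\frac12|b_m|^2=|B|^2+\Re(B^2e^{2im(n\cdot x-t)})$.

\emph{Step 2: The limiting dynamics.} Put $U_m(t):=\Phi_{f_m}(t_0)^*\Phi_{f_m}(t)$ for $t\ge t_0$. Let $U(t)$ be the unitary solution of
\[
U(t)=1+i\int_{t_0}^tU(r)\rho_r(|B|^2)\,\Id r,\qquad t\ge t_0,
\]
given by the Dyson series, and let $U(t):=1$ for $t<t_0$. We claim that $U_m(t)\to U(t)$ strongly for $t\ge t_0$.

Let $\psi\in\sQ$. In \eqref{duhamel} we may replace $a_{f_m}$ by $b_m$ in $Z_{f_m}$, by \eqref{imit}, at the cost of an error that tends to zero. The terms oscillating with the frequencies $\pm m$ and $\pm2m$ then tend to zero by Lem.~\ref{lemosc}. Hence
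\[
U_m(t)\psi-\psi-i\int_{t_0}^tU_m(r)\rho_r(|B|^2)\psi\,\Id r\xrightarrow{\;m\to\infty\;}0.
\]
By uniform boundedness this holds for all $\psi\in\HR$. For $\epsilon(t,\psi):=\limsup_m\|(U_m(t)-U(t))\psi\|$, Fatou's lemma gives $\epsilon(t,\psi)\le\int_{t_0}^t\epsilon(r,\rho_r(|B|^2)\psi)\,\Id r$. By induction, $\epsilon(t,\psi)\le2\|\psi\|C^k(t-t_0)^k/k!$ for all $k$, which proves the claim. As all these operators are unitary, the adjoints converge strongly as well.

\emph{Step 3: Using the gap.} By \eqref{cook} and \eqref{imit}, $\Phi_{f_m}(t)^*W^-(f_m)\to P$ strongly for every $t\le t_0$. Together with Step~2 this gives $\Phi_{f_m}(t)^*W^-(f_m)\to U(t)^*P$ strongly for every $t\in\RR$. Since $\Phi_{f_m}(t)$ commutes with $\rho_t(u)$, it follows that
\[
\ell\big(W^-(f_m)^*\rho_t(u)W^-(f_m)\big)\xrightarrow{\;m\to\infty\;}\ell\big(U(t)\rho_t(u)U(t)^*\big)
\]
pointwise and boundedly in $t$. So the limit has the gap $I$. The function $\ell(\rho_t(u))$ has it too, as the choice $f=0$ shows. The two functions agree for $t\le t_0$, hence everywhere by \eqref{halfline}.

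We now replace $\alpha$ by $\ve\alpha$ and compare the terms of order $\ve^2$. This yields
\[
\int_{-\infty}^t\ell\big([\rho_r(|B|^2),\rho_t(u)]\big)\,\Id r=0,\qquad t\in\RR.
\]
As $c$ and $\alpha$ vary, the linear span of the functions $|B|^2$ contains every function $e^{i\kappa\cdot x}\alpha_1(t-n\cdot x)$ with $\alpha_1\in C_0^\infty(\RR)$. By density, the measures $\mu_r(w):=1_{\{r<t\}}\ell([\rho_r(w),\rho_t(u)])$ satisfy \eqref{ray} for all Schwartz functions. Lem.~\ref{lemray} applies to every bounded interval, so $\mu_r(w)=0$ for a.e.\ $r$. By continuity,
\[
\ell([\rho(w),\rho_t(u)])=0,\qquad t>0,\quad u,w\in C(\overline\Lambda).
\]

\emph{Step 4: The sum rule.} For smooth real $u$ and $w$ we differentiate the last identity at $t=0$, using Lem.~\ref{lemheis}. Since $[\rho(w),D_u]=i\rho(\nabla u\cdot\nabla w)$, we obtain $\ell(\rho(\nabla u\cdot\nabla w))=0$. We take $u(x)=x_1$ and observe that the functions $\partial_{x_1}w$ are total in $C(\overline\Lambda)$.
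\end{proof}

\section{Derivation of Planck's law}\label{secplanck}

Let $\mathscr K:=\overline{\fN\Omega}$. The vector $\Omega$ is cyclic and separating for $\fN$ on $\mathscr K$. The commutant $\fN'$ on $\mathscr K$ consists of the restrictions of $E\fM'E$, where $E\in\fM'$ projects onto $\overline{\fM\Omega}$. In particular, $\fN'\Omega\subset\sE$. We define commuting selfadjoint operators $L$ and $H$ in $\mathscr K$ by
\[
e^{i(tL+sH)}X\Omega:=\tau^t(\sigma_{-s}(X))\Omega,\qquad X\in\fN.
\]
Spectral supports will refer to the pair $(L,H)$. For $\xi=(\lambda,n)\in\cO$ we put $y(\xi):=(\lambda,h(\xi))\in\RR^2$. By \eqref{cov},
\[
e^{i(tL+sH)}\vp^\pm(f)\Omega=\vp^\pm(e^{i(t\lambda+sh)}f)\Omega.
\]
So, for $f$ compactly supported in $\cO$, the vectors $\vp^\pm(f)\Omega$ have their spectral supports in $y(\supp f)$. Since $h$ is odd in $\lambda$, the vectors $\vp^\pm(f^\#)\Omega$ have theirs in $-y(\supp f)$.

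\begin{prop}\label{propcoll}
Let $\xi_i=(\lambda_i,n_i)\in\cO$ for $i=1,\dots,4$. Then
\begin{equation}\label{coll}
\lambda_1+\lambda_2=\lambda_3+\lambda_4\quad\Longrightarrow\quad h(\xi_1)+h(\xi_2)=h(\xi_3)+h(\xi_4).
\end{equation}
\end{prop}

\begin{proof}
Let $D\subset\RR^2$ be an open disc containing $y_0:=y(\xi_1)+y(\xi_2)$. Pick a real $F_0\in C_0^\infty(D)$ that equals $1$ near $y_0$. Then $F:=1-F_0$ is the Fourier transform of a finite measure. Let $B'\in\fN'$. Averaging $e^{i(tL+sH)}B'e^{-i(tL+sH)}$ with that measure, we obtain $B_F'\in\fN'$ with $B_F'\Omega=F(L,H)B'\Omega$. The Arveson spectrum of $B'_F$ lies in $\supp(F)$. Thus $B_F'$ maps vectors with spectral support in a compact set $C$ to vectors with spectral support in $\supp(F)+C$; see \cite[\S XI.1]{Ta}.

Choose neighborhoods $I_i\times\Sigma_i\subset\cO$ of $\xi_i$, $i=1,2$, so small that the closure of $y(I_1\times\Sigma_1)+y(I_2\times\Sigma_2)$ does not meet $\supp(F)$. For $f$ and $g$ supported in these neighborhoods, disjointness of spectral supports gives
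\[
\SP{B_F'\vp^-(f^\#)\Omega}{\vp^\pm(g)\Omega}=0,\qquad\SP{B_F'\vp^\pm(g^\#)\Omega}{\vp^-(f)\Omega}=0.
\]
The operator $B'_F$ commutes with the asymptotic fields. So, by Lem.~\ref{lemR}, the admissible functional $\SP{B_F'\Omega}{\cdot\,\Omega}$ annihilates $R(a_f,a_g)$. We apply Prop.~\ref{propxray} and use that $\fN'\Omega$ is dense in $\mathscr K$. For $\hat\zeta\in C_0^\infty(I_1+I_2)$ and $u\in C(\overline\Lambda)$, the operator
\[
X_{\zeta,u}:=\int_\RR\zeta(t)P\rho_t(u)P\,\Id t\in\fN
\]
then satisfies $F(L,H)X_{\zeta,u}\Omega=0$. Hence $X_{\zeta,u}\Omega$ has its spectral support in $D$.

Suppose that \eqref{coll} fails. Then the same argument applies to $\xi_3$ and $\xi_4$, with a disc disjoint from $D$. So there is an open interval $I\ni\lambda_1+\lambda_2$ such that $X_{\zeta,u}\Omega=0$, and hence $X_{\zeta,u}=0$, for all $u$ and all $\hat\zeta\in C_0^\infty(I)$. Since $W^-(f)\in\fN$, the functional $\ell=\omega$ satisfies the assumption of Prop.~\ref{propgap}. This gives $N=\omega(\rho(1))=0$, which is absurd.
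\end{proof}

\begin{proof}[Proof of {\rm(a)}$\Rightarrow${\rm(b)} in Thm.~\ref{thmmain}]
Let $\mathcal U:=\{(\lambda,n)\in\cX_+|\,|\lambda|<\varkappa\}$. The set where $\chi\neq0$ is open and dense in $(0,\varkappa)$, and each $\lambda_i$ is an open map on the hyperplane $\lambda_1+\lambda_2=\lambda_3+\lambda_4$. By continuity of $h$, \eqref{coll} therefore holds for all $\xi_i\in\mathcal U$.

The choice $\xi_2=\xi_4$ shows that $h(\lambda,n)$ does not depend on $n$ within $\mathcal U$. The choice $\xi_3=\xi_4$ shows that $h$ is locally midpoint affine in $\lambda$, hence locally affine. Let $\mathcal U_0$ be a connected component of $\mathcal U\cap\{\lambda>0\}$. On $\mathcal U_0$ we have $h=\beta\lambda+c$, that is, $\nu(\lambda n)=(e^{\beta\lambda+c}-1)^{-1}$, with constants $\beta,c\in\RR$. So $\nu$ cannot vanish at a boundary point of $\mathcal U_0$ in $(0,\varkappa)\times S^2$. Consequently, $\mathcal U_0$ is open and closed in $(0,\varkappa)\times S^2$ and equal to that set.

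Finally, \eqref{coll} with the frequencies $(\lambda,\lambda,3\lambda,-\lambda)$ and small $\lambda>0$ reads $2\beta\lambda+2c=2\beta\lambda$. Thus $c=0$, and $\beta>0$ because $h>0$ on $\mathcal U_0$.
\end{proof}

\section{Entropy bounds and the equilibrium state}\label{secexist}

For normal states $\eta$ and selfadjoint $B\in\fM$,
\begin{equation}\label{entin}
\eta(B)\le\Ent(\eta|\omega_0)+\log\omega_0(e^B).
\end{equation}
This follows from the classical inequality, because relative entropy decreases under restriction to the algebra generated by $B$; see \cite{OP}. Put $A^2:=\sum_j|A(q_j)|^2$. In the state $\omega_0$ and for given positions, the commuting operators $A_\mu(q_j)$ are centered Gaussian variables with bounded variances. Hence $\omega_0(e^{\delta A^2})<\infty$ for some $\delta>0$ that does not depend on $\gamma$. Since $\Lambda$ is bounded, we also have $\omega_0(e^{\gamma S/2})<\infty$.

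\begin{lem}\label{lemcomp}
Let $c\ge0$, and let $\eta_m$ be states with $\eta_m(B)\le c+\log\omega_0(e^B)$ for all selfadjoint $B\in\fM$. Then every weak-$*$ cluster point $\eta$ of $(\eta_m)$ is normal and has finite kinetic energy. Moreover, $\eta_m(Y_m^*Y_m)\to0$ whenever $Y_m\in\fM$ tends to zero strongly.
\end{lem}

\begin{proof}
With $B=rY_m^*Y_m$ we get $\limsup_m\eta_m(Y_m^*Y_m)\le c/r$ for every $r>0$. The state $\eta$ satisfies the same inequality as the $\eta_m$. The same reasoning shows that $\eta(B_\iota)\to0$ for every net $B_\iota\downarrow0$, so $\eta$ is normal.

Truncations of $\gamma S/2$ and $\delta A^2$ show that a vector $\psi$ representing $\eta$ lies in $\fdom(S)\cap\fdom(A^2)$. The vectors $(1+\ve\sN)^{-1}\psi\in\sQ$ converge to $\psi$. Their kinetic energies stay bounded, because $[A_\mu(q_j),(1+\ve\sN)^{-1}]=O(\ve^{1/2})$ in norm. Hence $\psi\in\fdom(T)$.
\end{proof}

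\begin{proof}[Proof of Cor.~\ref{corent}]
Suppose that the averaged entropy is bounded along some sequence $t_m\to\infty$. By \eqref{entin}, Lem.~\ref{lemcomp} applies to $\eta_m:=t_m^{-1}\int_0^{t_m}\eta\circ\tau^s\,\Id s$. Any cluster point is stationary, so (a) holds. By Sect.~\ref{secplanck}, (b) holds as well, contrary to the assumption.
\end{proof}

The next proof uses the approximation by bounded perturbations familiar from \cite{DJP03}.

\begin{prop}\label{propkms}
Under the assumption of Thm.~\ref{thmrte}, $\tau$ has a faithful normal $\beta$-KMS state of finite kinetic energy.
\end{prop}

\begin{proof}
Choose $\gamma\le\min\{\delta/2,\beta/4\}$ and put $\ve:=\gamma/\beta$. Then $\omega_0$ is a $\beta$-KMS state for the dynamics generated by $\ve S+L_{\rm f}$. On $\sD$ we have $S\le2T+A^2$ and $|V|\le\frac12T+c$ for some $c>0$. Put $B_-:=\ve A^2+c$, and let $B_+$ be the Friedrichs extension of $T+V-\ve S+B_-\ge0$ defined on $\sD$. Both operators are affiliated with $\fM$, as in Prop.~\ref{propdyn}. Furthermore, $\omega_0(B_+)<\infty$, since $\omega_0$ is represented by a vector in $\sD$.

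Let $B_m:=B_+\wedge m-B_-\wedge m$, and let $\tau_m$ be generated by $\ve S+L_{\rm f}+B_m$. These generators converge to $K$ on the core $\sD$. So $\tau_m^t(X)\to\tau^t(X)$ strongly for all $X\in\fM$. By Araki's perturbation theory, $\tau_m$ has a normal $\beta$-KMS state $\omega_m$, which minimizes $\eta\mapsto\Ent(\eta|\omega_0)+\beta\eta(B_m)$; see \cite{DJP03} and \cite[Ch.~12]{OP}. Comparing with $\omega_0$ and using \eqref{entin}, we obtain
\begin{align*}
\Ent(\omega_m|\omega_0)&\le\beta\omega_0(B_+)+\beta\omega_m(B_-\wedge m)\\
&\le\beta\omega_0(B_+)+\tfrac12\Ent(\omega_m|\omega_0)+\tfrac12\log\omega_0(e^{2\beta B_-}).
\end{align*}
So the entropies are uniformly bounded. By Lem.~\ref{lemcomp}, $(\omega_m)$ has a normal cluster point $\omega$ of finite kinetic energy.

By \cite[Prop.~5.3.12]{BR}, the KMS condition for $\omega_m$ is equivalent to
\[
\omega_m\Big(X\int\zeta(t)\tau_m^t(Y)\,\Id t\Big)=\omega_m\Big(\int\zeta(t+i\beta)\tau_m^t(Y)\,\Id t\;X\Big)
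\]
for all $X,Y\in\fM$ and $\hat\zeta\in C_0^\infty(\RR)$. By the last assertion of Lem.~\ref{lemcomp} and the Cauchy-Schwarz inequality, we may replace $\tau_m$ by $\tau$ here, up to an error that tends to zero. Hence $\omega$ is a $\beta$-KMS state for $\tau$. The support of a normal KMS state is central, so $\omega$ is faithful on the factor $\fM$.
\end{proof}

\begin{proof}[Proof of {\rm(b)}$\Rightarrow${\rm(a)} in Thm.~\ref{thmmain}]
The system is the tensor product of the free modes with $|k|\ge\varkappa$ and a part that depends on $\nu$ only through its values for $|k|<\varkappa$. On the latter part we take the restriction of the state from Prop.~\ref{propkms}, and on the former the quasi-free state.
\end{proof}

\section{Return to equilibrium}\label{secrte}

We now assume the situation of Thm.~\ref{thmrte} and let $\omega$ be the state from Prop.~\ref{propkms}. Then $P=1$, $\fh_+=\fh$, and $\sigma_s=\tau^{-\beta s}$. The algebra $\fM$ is in standard form, so we may choose $\Omega$ cyclic and separating. The operator $L$ of Sect.~\ref{secplanck} is the Liouvillean. If $X\in\fM$ is entire analytic for $\tau$, then $X\Omega\in\fM'\Omega$ by Tomita's theorem, and hence $X\sE\subset\sE$.

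\begin{prop}\label{propcomm}
The algebra $\mathfrak C$ of all $X\in\fM$ that commute with every $W^+(f)$ and every $W^-(f)$ consists of scalars.
\end{prop}

\begin{proof}
\emph{Step 1: The density.} By \eqref{cov}, $\mathfrak C$ is invariant under $\tau$. Its entire analytic elements are therefore strongly dense in it. Let $X$ be one of them, and let $\psi,\psi'\in\sE$. Then $\ell:=\SP{\psi'}{[X,\cdot\,]\psi}$ is admissible, and it annihilates all $R(a_f,a_g)$ by Lem.~\ref{lemR}. By Prop.~\ref{propxray}, there is an interval $I$ such that $X$ commutes with $\int\zeta(t)\rho_t(u)\,\Id t$ for all $u$ and all $\hat\zeta\in C_0^\infty(I)$. Since $X$ also commutes with $W^-(f)$, Prop.~\ref{propgap} applies and gives $[X,\rho(u)]=0$. By density and invariance, every $X\in\mathfrak C$ commutes with every $\rho_t(u)$.

\emph{Step 2: The velocities.} Let $X\in\mathfrak C$. The operators $\rho(u)$ generate the algebra of symmetric multiplication operators, which is maximal abelian on $\HR_{\rm at}$. Hence $X$ is multiplication by a bounded symmetric function $q\mapsto X(q)\in\fM_{\rm f}$. We let the same function act on $\widehat\HR$. Differentiating $[X,\rho_t(u)]=0$ at $t=0$, we find
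\[
\SP{X^*\psi'}{D_u\psi}=\SP{D_u\psi'}{X\psi},\qquad\psi,\psi'\in\sQ.
\]
Let $C_1,\dots,C_N\subset\Lambda$ be disjoint closed balls, and let $\xi,\xi'\in\widehat\sQ$ be supported in $C_1\times\dots\times C_N$. Choose $u(x)=x_\mu$ near $C_j$ and $u=0$ near the other balls. With $\psi=\Pi\xi$ and $\psi'=\Pi\xi'$ the previous identity becomes
\begin{equation}\label{weakcomm}
\SP{X^*\xi'}{v_{j,\mu}\xi}=\SP{v_{j,\mu}\xi'}{X\xi}.
\end{equation}
By a partition of unity, \eqref{weakcomm} holds for all $\xi,\xi'\in\widehat\sQ$ with compact supports away from $\partial(\Lambda^N)$ and from the sets $\{q_j=q_k\}$, $j\ne k$. Such vectors are dense in $\widehat\sQ$, because the latter sets have codimension three. So \eqref{weakcomm} holds on all of $\widehat\sQ$.

\emph{Step 3: The field.} Let $f\in\fh_0$. We apply \eqref{weakcomm} to $\tau^{-t}(X)\in\mathfrak C$, with $\xi'$ multiplied by the components of $a_f(q_j,t)$. This shows that $[X,Z_f(t)]=0$ as a form on $\sQ$. By Lem.~\ref{lemheis}, $\SP{\Phi_f(t)^*\psi'}{X\Phi_f(t)^*\psi}$ does not depend on $t$ for $\psi,\psi'\in\sQ$. Comparing $t=0$ with $t\to-\infty$, we get
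\[
W(f)XW(f)^*=W^-(f)XW^-(f)^*=X.
\]
Since $\fM_{\rm f}$ is a factor, $X(q)$ is a scalar for a.e.\ $q$. Now \eqref{weakcomm} says that $\nabla X=0$ in the sense of distributions. As $\Lambda^N$ is connected, $X$ is constant.
\end{proof}

We shall use the following consequence of the theorem of F.~and M.~Riesz. A finite complex measure $\mu$ on $\RR$ is absolutely continuous if its Fourier transform is square-integrable on a half-line. To see this, subtract from $\mu$ an $L^2$-density with the same Fourier transform on that half-line, and multiply the difference by $(\lambda\pm i)^{-1}$ with the appropriate sign. The result is a finite measure whose Fourier transform vanishes on a half-line, and the theorem says that it is absolutely continuous.

\begin{proof}[Proof of Thm.~\ref{thmrte}]
Let $P_{\rm s}$ project onto the singular subspace of $L$. Fix $X=C\otimes W(g)$ with $C\in\mathcal B(\HR_{\rm at})$ and $g\in\fh_0$. Define operators $Y$ and $Y^\sharp$ on $\sE$ by
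\[
YB'\Omega:=B'P_{\rm s}X\Omega,\qquad Y^\sharp B'\Omega:=B'P_{\rm s}X^*\Omega,\qquad B'\in\fM'.
\]
Let $f\in\fh_0$, $W:=W^\pm(f)$, $\psi=B_1'\Omega$, and $\psi'=B_2'\Omega$. The function
\[
\SP{\psi'}{[W,\tau^t(X)]\psi}=\SP{W^*\psi'}{B_1'e^{itL}X\Omega}-\SP{B_2'e^{itL}X^*\Omega}{W\psi}
\]
is the Fourier transform of a finite measure. For $\pm t>0$, replacing $W$ by $\Phi_f(t)$ on the left hand side causes a rapidly decaying error, by \eqref{cook} for $f$ and $-f$. Moreover,
\[
\|[\Phi_f(t),\tau^t(X)]\|=\|[W(f_t),X]\|\le\|C\|\,|\SP{\theta f_t}{\theta g}|,
\]
which is square-integrable in $t$ by Plancherel's theorem. So the measure is absolutely continuous. The total mass of its singular part is therefore zero, that is,
\begin{equation}\label{sing}
\SP{W^*\psi'}{Y\psi}=\SP{Y^\sharp\psi'}{W\psi},\qquad\psi,\psi'\in\sE.
\end{equation}

Let $\fM^\pm$ be the von Neumann algebra generated by the operators $W^\pm(f)$. By linearity and weak continuity, \eqref{sing} holds for all $W\in\fM^\pm$. The case $W=1$ shows that $Y^\sharp\subset Y^*$, so $Y$ is closable. If $W\in\fM^\pm$ is entire analytic, then $W\sE\subset\sE$, and \eqref{sing} gives $WY=YW$ on $\sE$. By construction, $Y$ also commutes with $\fM'$. Prop.~\ref{propcomm} says that $\fM^+$, $\fM^-$, and $\fM'$ together generate $\mathcal B(\HR)$. Hence the closure of $Y$ commutes with all bounded operators and is a scalar. In particular, $P_{\rm s}X\Omega\in\CC\Omega$. The vectors $X\Omega$ are total, so the singular subspace of $L$ is $\CC\Omega$.

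By the Riemann-Lebesgue lemma, $e^{itL}$ now converges weakly to the projection onto $\Omega$ as $|t|\to\infty$. For all $X\in\fM$ and $B'\in\fM'$ it follows that
\[
\SP{B'\Omega}{\tau^t(X)B'\Omega}=\SP{B'^*B'\Omega}{e^{itL}X\Omega}\longrightarrow\|B'\Omega\|^2\,\omega(X).
\]
The vector states given by $\sE$ are norm dense in the normal states, which completes the proof.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AW} Araki, H., Woods, E.J.: Representations of the canonical commutation relations describing a nonrelativistic infinite free Bose gas. \emph{J. Math. Phys.} \textbf{4}, 637--662 (1963)

\bibitem{BFS} Bach, V., Fr\"ohlich, J., Sigal, I.M.: Return to equilibrium. \emph{J. Math. Phys.} \textbf{41}, 3985--4060 (2000)

\bibitem{BR} Bratteli, O., Robinson, D.W.: \emph{Operator algebras and quantum statistical mechanics 2.} Second edition. Springer, Berlin, 1997.

\bibitem{CM} Coleman, S., Mandula, J.: All possible symmetries of the $S$ matrix. \emph{Phys. Rev.} \textbf{159}, 1251--1256 (1967)

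\bibitem{DG} Derezi\'nski, J., G\'erard, C.: \emph{Mathematics of quantization and quantum fields.} Cambridge University Press, Cambridge, 2013.

\bibitem{DJ} Derezi\'nski, J., Jak\v si\'c, V.: Return to equilibrium for Pauli-Fierz systems. \emph{Ann. Henri Poincar\'e} \textbf{4}, 739--793 (2003)

\bibitem{DJP03} Derezi\'nski, J., Jak\v si\'c, V., Pillet, C.-A.: Perturbation theory of $W^*$-dynamics, Liouvilleans and KMS-states. \emph{Rev. Math. Phys.} \textbf{15}, 447--489 (2003)

\bibitem{DJP26} Derezi\'nski, J., Jak\v si\'c, V., Pillet, C.-A.: Miniatures on open quantum systems. arXiv:2601.20373 (2026)

\bibitem{Eh} Ehrenfest, P.: Zur Planckschen Strahlungstheorie. \emph{Phys. Z.} \textbf{7}, 528--532 (1906)

\bibitem{Ei} Einstein, A.: Zur Quantentheorie der Strahlung. \emph{Phys. Z.} \textbf{18}, 121--128 (1917)

\bibitem{FL} Faris, W.G., Lavine, R.B.: Commutators and self-adjointness of Hamiltonian operators. \emph{Commun. Math. Phys.} \textbf{35}, 39--48 (1974)

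\bibitem{Fr} Fr\"ohlich, J.: Application of commutator theorems to the integration of representations of Lie algebras and commutation relations. \emph{Commun. Math. Phys.} \textbf{54}, 135--150 (1977)

\bibitem{FM} Fr\"ohlich, J., Merkli, M.: Another return of ``return to equilibrium''. \emph{Commun. Math. Phys.} \textbf{251}, 235--262 (2004)

\bibitem{GGT} Gell-Mann, M., Goldberger, M.L., Thirring, W.E.: Use of causality conditions in quantum theory. \emph{Phys. Rev.} \textbf{95}, 1612--1627 (1954)

\bibitem{HKT} Haag, R., Kastler, D., Trych-Pohlmeyer, E.B.: Stability and equilibrium states. \emph{Commun. Math. Phys.} \textbf{38}, 173--193 (1974)

\bibitem{HK} H{\o}egh-Krohn, R.: Asymptotic fields in some models of quantum field theory. I. \emph{J. Math. Phys.} \textbf{9}, 2075--2080 (1968)

\bibitem{JP96} Jak\v si\'c, V., Pillet, C.-A.: On a model for quantum friction. III. Ergodic properties of the spin-boson system. \emph{Commun. Math. Phys.} \textbf{178}, 627--651 (1996)

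\bibitem{JP98} Jak\v si\'c, V., Pillet, C.-A.: Ergodic properties of classical dissipative systems I. \emph{Acta Math.} \textbf{181}, 245--282 (1998)

\bibitem{Ko} K\"onenberg, M.: Return to equilibrium for an anharmonic oscillator coupled to a heat bath. \emph{J. Math. Phys.} \textbf{52}, 022110 (2011)

\bibitem{KMS} K\"onenberg, M., Merkli, M., Song, H.: Ergodicity of the spin-boson model for arbitrary coupling strength. \emph{Commun. Math. Phys.} \textbf{336}, 261--285 (2015)

\bibitem{M17} Matte, O.: Pauli-Fierz type operators with singular electromagnetic potentials on general domains. \emph{Math. Phys. Anal. Geom.} \textbf{20}, Art.~18 (2017)

\bibitem{M19} Matte, O.: Feynman-Kac formulas for Dirichlet-Pauli-Fierz operators with singular coefficients. arXiv preprint (June 2019)

\bibitem{MMS} Merkli, M., M\"uck, M., Sigal, I.M.: Instability of equilibrium states for coupled heat reservoirs at different temperatures. \emph{J. Funct. Anal.} \textbf{243}, 87--120 (2007)

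\bibitem{Mo} M{\o}ller, J.S.: Fully coupled Pauli-Fierz systems at zero and positive temperature. \emph{J. Math. Phys.} \textbf{55}, 075203 (2014)

\bibitem{OP} Ohya, M., Petz, D.: \emph{Quantum entropy and its use.} Springer, Berlin, 1993.

\bibitem{Pa} Pauli, W.: \"Uber das thermische Gleichgewicht zwischen Strahlung und freien Elektronen. \emph{Z. Phys.} \textbf{18}, 272--286 (1923)

\bibitem{Ro} Robinson, D.W.: Return to equilibrium. \emph{Commun. Math. Phys.} \textbf{31}, 171--189 (1973)

\bibitem{St} Stefanov, P.: Uniqueness of the multi-dimensional inverse scattering problem for time dependent potentials. \emph{Math. Z.} \textbf{201}, 541--559 (1989)

\bibitem{Ta} Takesaki, M.: \emph{Theory of operator algebras II.} Springer, Berlin, 2003.

\end{thebibliography}
\end{document}
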